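\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
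\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Point vortices and bounded vorticity]{Optimal rates and Gaussian fluctuations for the point vortex approximation of Yudovich solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of the 2D incompressible Euler equation on the torus by $N$ point vortices when the vorticity is only bounded. We prove that the error is controlled linearly by the initial error, which gives the optimal rates of convergence. For independently sampled vortices, we prove that the fluctuations converge to a Gaussian process governed by the linearized Euler equation.

These results hold for all times if the initial vorticity is continuous or is a regular vortex patch. For an arbitrary bounded vorticity they hold up to a time inversely proportional to its distance from the continuous functions. The rate previously known for bounded vorticity has an exponent that decays with time, and the previous central limit theorem requires a smooth and strictly positive vorticity. The proof tracks the smallest scale at which the vortices look like a bounded vorticity, and estimates the second variation of the Euler flow in Lagrangian variables.
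\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The point vortex system on the torus $\T=\mathbb R^2/\mathbb Z^2$ reads
\begin{equation}\label{eq:pv}
\dot x_i=\sum_{j\ne i}\gamma_jK(x_i-x_j),\qquad i=1,\dots,N.
\end{equation}
Here $\gamma_j>0$ is the circulation of the $j$-th vortex, and $K=\nabla^\perp G=(-\partial_2G,\partial_1G)$ is the Biot--Savart kernel, with $\Delta G=\delta_0-1$. On the ball $|x|<1/2$, the kernel $K$ differs by a smooth function from
\[
K_0(x)=\frac{x^\perp}{2\pi|x|^2}.
\]
Since the circulations have one sign, conservation of energy keeps distinct vortices apart, and solutions are global.

The system \eqref{eq:pv} is a classical model of a planar ideal fluid and the simplest of the vortex methods used in computation; see \cite{MB,MP}. For large $N$, the measure $\mu^N_t=\sum_i\gamma_i\delta_{x_i(t)}$ approximates a solution of the Euler equation
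\begin{equation}\label{eq:euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega .
\end{equation}
The standard class for \eqref{eq:euler} is that of bounded vorticities, in which Yudovich \cite{Yud} proved global existence and uniqueness. In this class the velocity is log-Lipschitz but in general not Lipschitz, and the H\"older exponent of the flow can decay exponentially in time \cite{BC}.

Rosenzweig \cite{Ros} proved quantitative convergence of point vortices to Yudovich solutions in the plane. His estimate shows the same decay: an initial error $\eps$ is bounded at time $t$ by $\eps^{\exp(-Ct)}$. For independently sampled vortices the initial error is of order $N^{-1/2}$, so an estimate of this type does not even bound the fluctuation field
\begin{equation}\label{eq:eta}
\eta^N_t=\sqrt N\,(\mu^N_t-\omega_t)
\end{equation}
at any positive time. Convergence of $\eta^N$ to a Gaussian process was proved by Wang, Zhao and Zhu \cite{WZZ} for $\omega_0\in C^4$ with $\inf\omega_0>0$.

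This leaves two questions. Does the rate of convergence really deteriorate as soon as the velocity fails to be Lipschitz? Does the central limit theorem need any regularity of the vorticity? We show that the answer to both is no.

\subsection{Assumptions}
Fix $T>0$, and let $\omega$ be the Yudovich solution with initial datum $\omega_0$. We measure the discontinuities of $\omega_0$ by
\[
J(\omega_0)=\inf_{g\in C(\T)}\|\omega_0-g\|_{L^\infty}.
\]
The first two assumptions describe the data.

\smallskip\noindent
\textbf{(A1) Bounded vorticity.} We have $0\le\omega_0\in L^\infty(\T)$. The initial positions are distinct, and $\sum_i\gamma_i=\Gamma:=\int\omega_0>0$.

\smallskip\noindent
\textbf{(A2) Independent sampling.} We have $\gamma_i=\Gamma/N$, and the positions $x_i(0)$ are independent with common density $\omega_0/\Gamma$.

\smallskip
The time interval is covered by either of the next two assumptions. The number $c_*>0$ is an absolute constant, fixed in Section \ref{sec:uniform}.

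\smallskip\noindent
\textbf{(A3) The general case.} $T\,J(\omega_0)<c_*$.

\smallskip\noindent
\textbf{(A4) The Lipschitz velocity case.} $\nabla u\in L^\infty([0,T]\times\T)$, and $\omega_0\in H^s(\T)$ for some $s\in(0,1)$.

\smallskip
The sign condition in (A1) does not restrict the fluid flow. On the torus $K*1=0$, so adding a constant to the vorticity leaves the velocity unchanged. Every Yudovich solution of \eqref{eq:euler} is therefore covered after such a shift.

Since $J(\omega_0)\le\|\omega_0\|_{L^\infty}/2$, Assumption (A3) holds for every bounded datum with $T=c_*/\|\omega_0\|_{L^\infty}$. If $\omega_0$ is continuous, it holds for every $T$, whatever the modulus of continuity. Assumption (A4) is designed for vortex patches; see Section \ref{sec:app}.

\subsection{Main results}
Let $L^p_{\rm df}$ be the space of divergence-free, mean-zero vector fields in $L^p(\T)$. A \emph{test field} is a smooth divergence-free vector field. The limit of the fluctuations is described by the linearized Euler equation
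\begin{equation}\label{eq:lin}
\partial_tw+u\cdot\nabla w+w\cdot\nabla u+\nabla\pi=0,\qquad\dv w=0 .
\end{equation}

\begin{definition}\label{def:sol}
A solution of \eqref{eq:lin} is a bounded, weakly continuous map $w:[0,T]\to L^{4/3}_{\rm df}$ such that for every test field $\Theta$ and every $t\in[0,T]$,
\[
\langle w_t,\Theta\rangle=\langle w_0,\Theta\rangle+\int_0^t\cB(u_\tau,w_\tau;\Theta)\dd\tau,\qquad
\cB(u,w;\Theta):=\int(u\otimes w+w\otimes u):\nabla\Theta .
\]
\end{definition}

Under (A3) or (A4), each $w_0\in L^{3/2}_{\rm df}$ gives rise to exactly one solution (Proposition \ref{prop:lin}). We denote it by $S_tw_0$. Since $K\in L^{3/2}_{\rm df}$, we may define, for smooth $\varphi$,
\[
P_t\varphi(x)=\big\langle\curl S_tK(\cdot-x),\varphi\big\rangle .
\]

Our first result is deterministic. It involves neither the energy of the vortices nor the distances between them.

\begin{theorem}\label{thm:stab}
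Assume {\rm(A1)}, and either {\rm(A3)} or {\rm(A4)}. There is a constant $C_T$, depending only on $\omega_0$ and $T$, such that
\[
\sup_{t\le T}\|K*(\mu^N_t-\omega_t)\|_{L^{4/3}}\le C_T\,\|K*(\mu^N_0-\omega_0)\|_{L^{3/2}} .
\]
\end{theorem}

The left-hand side controls the Wasserstein distance, because
\[
W_1(\mu,\omega):=\sup_{\|\nabla\varphi\|_{L^\infty}\le1}\langle\mu-\omega,\varphi\rangle\le\|K*(\mu-\omega)\|_{L^1}.
\]
For vortices started on a grid, we deduce that $W_1(\mu^N_t,\omega_t)$ is of exact order $N^{-1/2}$ at every $t\le T$ (Corollary \ref{cor:grid}).

Our main result concerns random data.

\begin{theorem}\label{thm:clt}
Assume {\rm(A1)--(A3)}.
\begin{enumerate}[label=\rm(\roman*)]
\item There is $C_T$ such that for all $N\ge2$,
\begin{equation}\label{eq:rates}
\E\sup_{t\le T}\|K*(\mu^N_t-\omega_t)\|_{L^{4/3}}\le C_T\sqrt{\frac{\log N}N},\qquad
\E\sup_{t\le T}\|\mu^N_t-\omega_t\|_{H^{-5}}\le\frac{C_T}{\sqrt N}.
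\end{equation}
\item The fluctuations are asymptotically linear:
\begin{equation}\label{eq:linearization}
\lim_{N\to\infty}\E\sup_{t\le T}\big\|\eta^N_t-\curl S_t(K*\eta^N_0)\big\|_{H^{-5}}=0 .
\end{equation}
\item The sequence $\eta^N$ converges in law in $C([0,T],H^{-5})$ to the centered Gaussian process $\eta$ with covariance
\begin{equation}\label{eq:cov}
\E\,\langle\eta_t,\varphi\rangle\langle\eta_\tau,\psi\rangle=\Gamma\,\langle\omega_0,P_t\varphi\,P_\tau\psi\rangle-\langle\omega_0,P_t\varphi\rangle\langle\omega_0,P_\tau\psi\rangle .
\end{equation}
Moreover, $\E\|\eta_t\|_{H^{-5}}^2>0$ for every $t\le T$.
\end{enumerate}
\end{theorem}

Both rates in \eqref{eq:rates} are optimal. For the second this follows from (iii). The first is the order of the optimal matching cost for uniform points \cite{AKT}, so it is already attained at $t=0$.

When the velocity is Lipschitz, the jumps of the vorticity no longer restrict the time.

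\begin{theorem}\label{thm:lip}
The conclusions of Theorem \ref{thm:clt} also hold under {\rm(A1)}, {\rm(A2)} and {\rm(A4)}. In this case the expectation in \eqref{eq:linearization} is $O(N^{-s/100})$.
\end{theorem}

For a discontinuous vorticity that does not satisfy (A4), our proofs stop at the time $c_*/J(\omega_0)$. We do not know whether the conclusions persist after that time, nor whether \eqref{eq:lin} remains well posed.

\subsection{Related literature}
Convergence of point vortices to smooth Euler flows was proved by Goodman, Hou and Lowengrub \cite{GHL}. Schochet \cite{Sch} treated weak solutions by compactness, using the symmetrized formulation that underlies Delort's theorem \cite{Del}. Hauray \cite{Hau} obtained Wasserstein estimates for well-separated configurations. The relative entropy method of Jabin and Wang \cite{JW} gives the rate $N^{-1/2}$ for regular vorticities bounded away from zero.

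The modulated energy method of Duerinckx \cite{Due} and Serfaty \cite{Ser} gives sharp rates when the velocity is Lipschitz; see the survey \cite{Ros26}. Under (A4), the new point is therefore the central limit theorem. For merely bounded vorticity, the work closest to ours is \cite{Ros}, described above. Coulomb flows with bounded density are studied in \cite{JQWZ}. Nguyen and Serfaty \cite{NS} recently proved singular mean-field limits with a metric built from mollifications at many scales. Our control quantity also uses mollifications at all scales, with a smallest scale that varies from point to point.

For regular interactions, the study of fluctuations goes back to Braun and Hepp \cite{BH}; see \cite{FM} for diffusions. Wang, Zhao and Zhu \cite{WZZ} treated singular kernels, including \eqref{eq:pv} with and without noise. They work in a stronger topology than ours and rely on the entropy bound of \cite{JW}. Cecchin and Nikolaev \cite{CN} obtained rates in the viscous case. Duerinckx and Jabin \cite{DJ} identified the fluctuations of singular systems by duality, for sufficiently regular limit solutions. Fluctuations of vortices in Gibbs equilibrium are the subject of \cite{BG,GR,GLR}. We know of no earlier central limit theorem for \eqref{eq:pv} around a flow with non-Lipschitz velocity, or around a vortex patch.

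\subsection{Methodology and difficulties}
The velocity error $v=K*(\mu^N-\omega)$ formally solves
\[
\partial_tv+u\cdot\nabla v+v\cdot\nabla u+\dv(v\otimes v)+\nabla\pi=0 .
\]
There are three difficulties.

The first is that $\nabla u$ is unbounded. Its $L^q$ norm grows at most linearly in $q$, so one can hope for a linear estimate in $L^p$ with an exponent $p$ that decreases in time. For transport equations, losing estimates go back to Bahouri and Chemin \cite{BC}, and versions that lose integrability appear in \cite{CDE,BN}. We use such a version in Lemma \ref{lem:loss}.

The second is that this forces us to leave $L^2$. We can then no longer use the energy to control $v\otimes v$, which is not locally integrable. We introduce instead a length $L(x)$, the smallest scale above which all mollifications of $v$ at $x$ are bounded by $L(x)$. Since $\mu^N\ge0$, the vortices have bounded density above this scale. Below it, the cancellation of Delort \cite{Del} and Schochet \cite{Sch} shows that $v\otimes v$ acts on test fields like a function of size $L^2$, however the vortices are arranged. The $L^p$ norms of $L$ and $v$ are comparable for $1<p<2$. We estimate $L$ along the Euler flow by maximal functions, as Crippa and De Lellis \cite{CDL} did for distances between trajectories. This gives Theorem \ref{thm:stab}. The function $L$ resembles the minimal radius of stochastic homogenization \cite{GNO}.

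The third difficulty appears in the central limit theorem. Theorem \ref{thm:stab} and compactness show that $v_t=S_tv_0+o(\|v_0\|_{L^{3/2}})$ in a weak norm. Without regularity of $\omega_0$ this argument gives no rate, while $\|v_0\|_{L^{3/2}}$ is of order $\sqrt{\log N/N}$. We therefore insert a random Yudovich solution between $\mu^N$ and $\omega$. Its datum is $\omega_0+m$, where $m$ is a bounded function carrying the initial fluctuations at scales larger than $MN^{-1/2}$. The distance from the vortices to this solution is $O(N^{-1/2})$, with no logarithm.

It remains to compare two Yudovich solutions. We do this in Lagrangian variables, where the flow depends smoothly on the data without loss of derivatives, an observation due to Ebin and Marsden \cite{EM}. We bound the second variation, uniformly over the relevant bounded data, by the square of a norm of $m$ of order $-1/2$. The square of this norm has size $M^{-1}N^{-1/2}$. Letting $N\to\infty$ and then $M\to\infty$ proves \eqref{eq:linearization}.

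\subsection{Notations}
Multiplying $\omega_0$ and all $\gamma_i$ by a positive constant, and dividing time by it, preserves the equations and the assumptions. From now on we suppose that
\[
\|\omega_0\|_{L^\infty}\le1,\qquad\text{so that}\quad\Gamma\le1 .
\]
The letter $C$ denotes absolute constants. The constant in $a\lesssim b$ may also depend on $T$, on $\omega_0$, and on the number $A$ in Definition \ref{def:adm}.

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $|x-y|$ for the distance on $\T$, and $\cM$ for the Hardy--Littlewood maximal operator. Repeated coordinate indices are summed, and $D_t=\partial_t+u\cdot\nabla$. For a function $k$ supported in the unit ball, $k_r=r^{-2}k(\cdot/r)$. We fix a smooth radial probability density $\chi$, supported in the unit ball and positive for $|x|\le1/2$.

Let $\Pi=I-\nabla\Delta^{-1}\dv$ be the Leray projector and $\cR=2\Pi-I$. For divergence-free $u$ and $w$ we have $\dv\partial_j(u_jw)=\dv(w\cdot\nabla u)$, and hence
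\begin{equation}\label{eq:leray}
\Pi\big(\partial_j(u_jw)+w\cdot\nabla u\big)=\partial_j(u_jw)+\cR(w\cdot\nabla u).
\end{equation}

\subsection{Structure of the paper}
Section \ref{sec:stab} introduces the scale $L$ and proves Theorem \ref{thm:stab}. Section \ref{sec:clt} treats the linearized equation and the second variation, and proves Theorem \ref{thm:clt}. Theorem \ref{thm:lip} is proved in Section \ref{sec:lip}. Section \ref{sec:app} gives examples and the application to grids. Appendix \ref{app:tools} states the classical results we use, and Appendix \ref{app:loss} proves Lemma \ref{lem:loss}.

\section{Stability Estimates}\label{sec:stab}

In this section $\mu=\mu^N$ is any solution of \eqref{eq:pv}, and $\omega$ is any Yudovich solution with $\|\omega\|_\infty\le2$ and $\int\omega=\sum_i\gamma_i$. We allow $\omega$ to change sign, because the estimates will also be applied to perturbations of $\omega_0$. Put
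\[
u=K*\omega,\qquad\nu=\mu-\omega,\qquad v=K*\nu .
\]
Then $\curl v=\nu$, $|\nu|(\T)\le4$ and $\|v\|_{3/2}\le C$. Since $\mu\ge0$, we also have the inequality of measures
\begin{equation}\label{eq:pos}
|\nu|\le\nu+4\dd x .
\end{equation}

\subsection{The quadratic term}
The following form of the equation is essentially the one in \cite{Sch}.

\begin{lemma}\label{lem:weak}
For every test field $\Theta$ and every $t$, the limit
\[
\cQ_t(\Theta)=\lim_{\ell\to0}\int(\chi_\ell*v_t)\otimes(\chi_\ell*v_t):\nabla\Theta
\]
exists, and
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm dt}\langle v_t,\Theta\rangle=\cB(u_t,v_t;\Theta)+\cQ_t(\Theta).
\end{equation}
\end{lemma}

\begin{proof}
Constant fields contribute nothing, so let $\Theta=-\nabla^\perp\varphi$. Then $\langle v,\Theta\rangle=\langle\nu,\varphi\rangle$. Define
\[
H(x,y)=\tfrac12K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big),\qquad H(x,x)=0 .
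\]
This function is bounded, and continuous off the diagonal. Since $K$ is odd,
\[
\frac{\mathrm d}{\mathrm dt}\langle\sigma_t,\varphi\rangle=\iint H\dd\sigma_t\dd\sigma_t\qquad\text{for }\sigma=\mu\text{ and for }\sigma=\omega .
\]

For a smooth function $\sigma$ and $z=K*\sigma$, the identity $z\cdot\nabla\sigma=\curl(z\cdot\nabla z)$ gives
\[
\iint H\dd\sigma\dd\sigma=\int z\otimes z:\nabla\Theta .
\]
Next, $H*(\chi_\ell\otimes\chi_\ell)$ converges boundedly to $H$ at every point. On the diagonal this holds because, for $|a|,|b|\le\ell$ and $e=(a-b)/|a-b|$,
\[
H(x+a,x+b)=\frac1{4\pi}\,e^\perp\cdot\nabla^2\varphi(x)e+O(\ell),
\]
and the main term has average zero over the unit circle. For every finite measure $\sigma$, with $z=K*\sigma$, it follows that
\[
\iint H\dd\sigma\dd\sigma=\lim_{\ell\to0}\int(\chi_\ell*z)\otimes(\chi_\ell*z):\nabla\Theta .
\]
Apply this to $\mu$, for which $z=u+v$, and to $\omega$, and subtract. The cross terms converge to $\cB(u,v;\Theta)$, since $u$ is continuous and $v\in L^1$.
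\end{proof}

\subsection{The minimal scale}
We fix the time in this subsection. Let $r_0=1/20$ and $0<\eps<r_0$. Define
\[
V_r=\big(\chi_r*v,\ r\nabla(\chi_r*v)\big),\qquad
L(x)=\max\Big\{\eps,\ \sup_{\eps\le r\le r_0}\min\big(r,|V_r(x)|\big)\Big\}.
\]
The floor $\eps$ is auxiliary, and no constant will depend on it. The definition gives
\begin{equation}\label{eq:L}
\eps\le L\le r_0,\qquad L\le\eps+C\cM v,\qquad |V_r(x)|\le L(x)\quad\text{if }L(x)<r\le r_0 .
\end{equation}
Using continuity in $r$, and $|V_{r_0}|\le C$ in the case $L(x)=r_0$, we also get
\begin{equation}\label{eq:V}
|V_r(x)|\le Cr\qquad\text{if }L(x)\le r\le r_0 .
\end{equation}

\begin{lemma}\label{lem:local}
\begin{enumerate}[label=\rm(\roman*)]
\item Let $L(x)\le R\le r_0$, and let $\nu'$ be the restriction of $\nu$ to $B(x,4R)$. Then $\nu'$ has total variation at most $CR^2$, and
\[
v=K_0*\nu'+h\quad\text{on }B(x,3R),\qquad\text{with }|h|\le CR .
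\]
In particular, $\int_{B(x,3R)}|v|^p\le CR^{2+p}$ for $1\le p\le3/2$.
\item The function $L$ is Lipschitz, with an absolute constant $C_0\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:pos} and \eqref{eq:V}, for $L(x)\le r\le r_0$ we have
\[
\chi_r*|\nu|(x)\le|\curl(\chi_r*v)(x)|+4\le C .
\]
Together with the bound on the total mass, this yields
\begin{equation}\label{eq:mass}
|\nu|(B(x,r))\le Cr^2\qquad\text{for all }r\ge L(x).
\end{equation}
This bounds $\nu'$, and Minkowski's inequality gives $\int_{B(x,3R)}|K_0*\nu'|^p\le CR^{2+p}$.

The remainder is $h=(K-K_0)*\nu'+K*(\nu-\nu')$. Summing \eqref{eq:mass} over dyadic annuli, we find on $B(x,3R)$ that
\[
|\nabla^2h|\le C+C\int_{|z-x|\ge4R}\frac{\mathrm d|\nu|(z)}{|z-x|^3}\le\frac CR .
\]
On this ball $h$ has zero divergence and zero curl, so it is harmonic. The mean value property gives $h(x)=\chi_R*h(x)$ and $\nabla h(x)=\nabla(\chi_R*h)(x)$. By \eqref{eq:V} and the $L^1$ bound on $K_0*\nu'$, we obtain $|h(x)|+R|\nabla h(x)|\le CR$. Taylor's formula now gives $|h|\le CR$.

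(ii) Let $d=|x-y|$ and $L(x)+d<r\le r_0$. On the segment from $x$ to $y$, part (i) gives
\[
|\nabla V_r|\le Cr^{-3}\int_{B(x,2r)}|v|\le C_0 .
\]
Hence $|V_r(y)|\le L(x)+C_0d$ by \eqref{eq:L}. For the other radii, $r\le L(x)+d$. Therefore $L(y)\le L(x)+C_0d$.
\end{proof}

We can now bound both $v$ and the quadratic term by $L$. Set
\[
\cN(x)=\int\frac{L(y)^2}{(L(y)+|x-y|)^3}\dd y .
\]

\begin{lemma}\label{lem:quad}
\begin{enumerate}[label=\rm(\roman*)]
\item For $4/3\le p\le3/2$, we have $\|v\|_p+\|\cN\|_p\le C\|L\|_p$ and $\|L\|_p\le\eps+C\|v\|_p$.
\item Every test field satisfies $|\cQ(\Theta)|\le C\|\Theta\|_{C^2}\|v\|_{4/3}^{4/3}$.
\item Let $r\ge L(x)$. If a test field satisfies $|\nabla^n\Theta(y)|\le(r+|x-y|)^{-2-n}$ for $n=1,2$ and all $y$, then $|\cQ(\Theta)|\le C\cN(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L$ is positive and Lipschitz, the Whitney construction gives a finite cover of $\T$ by balls $B_j=B(y_j,R_j/(10C_0))$, where $R_j=L(y_j)$. The cover has bounded overlap and carries a smooth partition of unity $\theta_j$ with $|\nabla\theta_j|\le C/R_j$. On $B_j$ we have $R_j/2\le L\le2R_j$.

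(i) Lemma \ref{lem:local} gives $\int|v|^p\le C\sum_jR_j^{2+p}\le C\int L^p$. For $f\ge0$ we have $\int\cN f\le C\int L\,\cM f$, and duality bounds $\|\cN\|_p$. The last inequality follows from \eqref{eq:L}.

For (ii) and (iii), we first show that
\begin{equation}\label{eq:Qsum}
|\cQ(\Theta)|\le C\sum_jR_j^4\Big(\sup_{B_j}|\nabla\Theta|+R_j\sup_{B_j}|\nabla^2\Theta|\Big).
\end{equation}
Fix $j$, and let $Z$ be $\theta_j$ times the symmetric part of $\nabla\Theta$. This matrix is traceless. For $\ell<\eps$, Lemma \ref{lem:local} with $x=y_j$ and $R=R_j$ gives
\[
\chi_\ell*v=K_0*\nu''+h\quad\text{on }B_j,
\]
where $\nu''=\chi_\ell*\nu'$ is smooth, $\|\nu''\|_1\le CR_j^2$ and $|h|\le CR_j$.

Consider $\int(\chi_\ell*v)\otimes(\chi_\ell*v):Z$. The terms containing $h$ are at most $CR_j^4\|Z\|_\infty$. The remaining term is $\iint\Lambda(a,b)\nu''(a)\nu''(b)\dd a\dd b$, where
\[
\Lambda(a,b)=\int K_0(z-a)\otimes K_0(z-b):Z(z)\dd z .
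\]
Identify $\mathbb R^2$ with $\mathbb C$, keep $\mathrm dz$ for area measure, and put $f=Z_{11}+iZ_{12}$. Since $Z$ is symmetric and traceless, for $a\ne b$ we have
\[
\Lambda(a,b)=-\frac1{4\pi^2}\operatorname{Re}\int\frac{f(z)\dd z}{(z-a)(z-b)}=-\frac1{4\pi^2}\operatorname{Re}\frac{F(a)-F(b)}{a-b},\qquad F(a)=\int\frac{f(z)}{z-a}\dd z .
\]
Thus $|\Lambda|\le C\|\nabla F\|_\infty\le CR_j\|\nabla Z\|_\infty$. Summing over $j$ and letting $\ell\to0$ proves \eqref{eq:Qsum}.

(ii) Since $L\le1$, \eqref{eq:Qsum} gives $|\cQ(\Theta)|\le C\|\Theta\|_{C^2}\int L^{4/3}$. Use (i) and let $\eps\to0$.

(iii) The Lipschitz bound gives $L(y)+|x-y|\le C(r+|x-y|)$. Also, $L(y)+|x-y|$ varies by at most a constant factor over $B_j$. The $j$-th term of \eqref{eq:Qsum} is therefore at most $C\int_{B_j}L(y)^2(L(y)+|x-y|)^{-3}\dd y$.
\end{proof}

\subsection{Uniform estimates}\label{sec:uniform}
The next definition isolates what we need from the velocity. The absolute constant $c_0$ is fixed in Remark \ref{rem:c0}.

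\begin{definition}\label{def:adm}
A Yudovich solution is \emph{admissible} with constant $A$ if $\|\omega\|_\infty\le2$ and
\begin{equation}\label{eq:adm}
\|\nabla u_t\|_q\le A+\frac{c_0\,q}T\qquad\text{for all }q\ge2\text{ and }t\in[0,T].
\end{equation}
\end{definition}

\begin{lemma}\label{lem:loss}
Let a vector field $u$ satisfy \eqref{eq:adm}, and let $C_1>0$ satisfy $384\,C_1c_0\le1$. Let $1<p_1<p_0$ with $\frac1{12}\le\frac1{p_1}-\frac1{p_0}\le\frac14$, and let $\sup_{t\le T}\|f_t\|_{p_0}<\infty$. Suppose that
\begin{equation}\label{eq:loss}
\|f_t\|_p\le a+C_1\int_0^t\big(1+\|\nabla u_\tau\|_{q(\tau)}\big)\|f_\tau\|_{\tilde p(\tau)}\dd\tau,\qquad\frac1{q(\tau)}=\frac1p-\frac1{\tilde p(\tau)},
\end{equation}
for all $t\le T$, all $p\in[p_1,p_0)$ and all continuous $\tilde p:[0,t]\to(p,p_0]$. Then
\[
\sup_{t\le T}\|f_t\|_{p_1}\le4a\,e^{8C_1(1+A)T}.
\]
\end{lemma}

The proof is in Appendix \ref{app:loss}.

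\begin{remark}\label{rem:c0}
We use this lemma finitely many times, each time with an absolute constant $C_1$ that does not depend on $c_0$. We fix $c_0$ so that $384\,C_1c_0\le1$ in all cases.

When $u$ is divergence free, its flow preserves measure. By H\"older's inequality, \eqref{eq:loss} then holds with $a=\|f_0\|_{p_0}+Tb$ whenever $f$ is smooth and
\[
\|D_tf\|_p\le C_1\big\|(1+|\nabla u|)f\big\|_p+b\qquad\text{for }p_1\le p<p_0 .
\]
\end{remark}

Let $C_2$ be an absolute constant such that $\|\nabla K*h\|_q\le C_2\,q\,\|h\|_\infty$ for $q\ge2$ (Lemma \ref{lem:harm}). We define
\[
c_*=c_0/C_2 .
\]
Under (A3), choose $g_0\in C^1$ with $\|\omega_0-g_0\|_\infty<c_*/T$, and put
\[
\cY=\big\{g+h:\ \|g+h\|_\infty\le2,\ \ \|g\|_{C^1}\le\|g_0\|_{C^1},\ \ \|h\|_\infty\le c_*/T\big\}.
\]
This set is convex and invariant under mollification. There is $\delta\in(0,1]$ such that
\begin{equation}\label{eq:delta}
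\omega_0+m\in\cY\qquad\text{whenever }\|m\|_\infty\le\delta .
\end{equation}

\begin{lemma}\label{lem:class}
All Yudovich solutions with data in $\cY$ are admissible, with the same constant $A$.
\end{lemma}

\begin{proof}
The solution with datum $g+h$ is $g\circ X_t^{-1}+h\circ X_t^{-1}$, where $X$ is its flow. By Lemma \ref{lem:yud}, the first term is bounded in a H\"older space, uniformly over $\cY$ and $t\le T$. By Schauder's estimate, its contribution to $\nabla u$ is bounded by a constant $A$. The contribution of the second term has $L^q$ norm at most $C_2\,q\,c_*/T$.
\end{proof}

\begin{proposition}\label{prop:stab}
If $\omega$ is admissible, then $\sup_{t\le T}\|v_t\|_{4/3}\lesssim\|v_0\|_{3/2}$, with a constant that depends only on $A$ and $T$.
\end{proposition}

\begin{proof}
\emph{Step 1: evolution of $L$.} Let $X_t$ be the flow of $u$. Fix $y$, and set $f_r(t)=V_r(t,X_t(y))$ and $\lambda(t)=L(t,X_t(y))$. The function $V_r$ is the convolution of $\nu_t$ with a smooth kernel. Hence $f_r'(t)$ is jointly continuous in $t$ and $r\in[\eps,r_0]$, and $\lambda$ is Lipschitz.

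For $r\le\lambda(t)$ we have $\min(r,|f_r(t+h)|)\le\lambda(t)$. For $r>\lambda(t)$, \eqref{eq:L} gives
\[
|f_r(t+h)|\le\lambda(t)+h|f_r'(t)|+o(h)
\]
as $h\downarrow0$, uniformly in $r$. Thus $\lambda'(t)\le D(t,X_t(y))$ for almost every $t$, where
\[
D(t,x)=\sup_{L(t,x)\le r\le r_0}|D_tV_r(t,x)| .
\]
Since $X_t$ preserves measure,
\begin{equation}\label{eq:Lp}
\|L_t\|_p\le\|L_0\|_p+\int_0^t\|D(\tau,\cdot)\|_p\dd\tau .
\end{equation}

\emph{Step 2: pointwise bound on $D$.} Each component of $V_r(x)$ has the form $e\cdot(k_r*v)(x)$, where $e$ is a coordinate vector and $k\in\{\chi,\partial_1\chi,\partial_2\chi\}$. It equals $\langle v,\Theta_{x,r}\rangle$, with the test field $\Theta_{x,r}=\Pi(k_r(x-\cdot)e)$. From $|\nabla^nG(y)|\le C|y|^{-n}$ for $1\le n\le4$, we get
\[
|\nabla^n\Theta_{x,r}(y)|\le C(r+|x-y|)^{-2-n},\qquad n=1,2 .
\]
By \eqref{eq:weak} and \eqref{eq:leray},
\[
D_t\big(e\cdot k_r*v\big)(x)=\int\nabla k_r(x-y)\cdot\big(u(x)-u(y)\big)\,e\cdot v(y)\dd y-e\cdot k_r*\cR(v\cdot\nabla u)(x)+\cQ(\Theta_{x,r}).
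\]
Put $g=\cM\nabla u$. We bound the first term using $|u(x)-u(y)|\le C|x-y|(g(x)+g(y))$, and the last term by Lemma \ref{lem:quad}(iii). This gives
\[
D\le C\big(g\,\cM v+\cM(gv)+\cM\cR(v\cdot\nabla u)+\cN\big).
\]

\emph{Step 3: conclusion.} Let $4/3\le p<\tilde p\le3/2$ and $1/q=1/p-1/\tilde p$. H\"older's inequality, Lemma \ref{lem:harm} and Lemma \ref{lem:quad}(i) give
\[
\|D\|_p\le C\big(\|\nabla u\|_q\|v\|_{\tilde p}+\|L\|_p\big)\le C\big(1+\|\nabla u\|_q\big)\|L\|_{\tilde p}.
\]
Insert this in \eqref{eq:Lp}, and apply Lemma \ref{lem:loss} with $(p_0,p_1)=(3/2,4/3)$. We obtain
\[
\|v_t\|_{4/3}\le C\|L_t\|_{4/3}\lesssim\|L_0\|_{3/2}\le\eps+C\|v_0\|_{3/2}.
\]
Finally let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Under (A3), the solution $\omega$ is admissible by Lemma \ref{lem:class}. Under (A4), it is admissible with $A=\|\nabla u\|_{L^\infty}$. Proposition \ref{prop:stab} applies in both cases.
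\end{proof}

\section{The Gaussian Limit}\label{sec:clt}

We now return to the solution $\omega$ with datum $\omega_0$. We prove two expansions, one for the vortices around a nearby Yudovich solution and one for that solution around $\omega$. We then split the initial fluctuation so that both apply.

\subsection{The linearized equation}

\begin{proposition}\label{prop:lin}
Let $\omega$ be admissible. For each $w_0\in L^{3/2}_{\rm df}$, equation \eqref{eq:lin} has a solution $S_tw_0$ with
\[
\sup_{t\le T}\|S_tw_0\|_{4/3}\lesssim\|w_0\|_{3/2}.
\]
A solution that vanishes at one time vanishes identically. In particular, solutions are unique and $S_t$ is injective.
\end{proposition}

\begin{proof}
By \eqref{eq:leray}, the equation reads
\[
\partial_tw+\partial_j(u_jw)=-\cR(w\cdot\nabla u),
\]
and the $L^p$ norm of the right-hand side is at most $C\||\nabla u|w\|_p$ for $6/5\le p\le3/2$.

For existence, mollify $u$ and $w_0$ in space, which preserves \eqref{eq:adm}. The resulting linear equation has a solution that is smooth in space, divergence free and of mean zero. Lemma \ref{lem:loss} with $(p_0,p_1)=(3/2,4/3)$ bounds it uniformly in $L^{4/3}$, and a weak limit solves \eqref{eq:lin}.

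Now let a solution vanish at some time. By Lemma \ref{lem:dl}, it satisfies \eqref{eq:loss} with $a=0$ and $(p_0,p_1)=(4/3,6/5)$, both forward and backward from that time. Condition \eqref{eq:adm} remains true on shorter intervals, so Lemma \ref{lem:loss} gives $w=0$.
\end{proof}

In the next statement, $S_t$ is the linearized flow around the fixed solution $\omega$.

\begin{proposition}\label{prop:first}
Assume {\rm(A3)}. There is a bounded nondecreasing function $\varpi$ with $\varpi(0+)=0$ and the following property. Let $\tilde\omega$ be a Yudovich solution with datum in $\cY$, let $\mu$ be a solution of \eqref{eq:pv} with the same total mass as $\tilde\omega$, and let $v=K*(\mu-\tilde\omega)$. Then
\[
\sup_{t\le T}\|v_t-S_tv_0\|_{H^{-4}}\le\|v_0\|_{3/2}\ \varpi\big(\|v_0\|_{3/2}+\|K*(\tilde\omega_0-\omega_0)\|_2\big).
\]
\end{proposition}

\begin{proof}
By Propositions \ref{prop:stab} and \ref{prop:lin}, the fields $w=(v-Sv_0)/\|v_0\|_{3/2}$ are uniformly bounded in $L^\infty_tL^{4/3}$. It suffices to show that $w\to0$ in $C([0,T],H^{-4})$ along every sequence for which the argument of $\varpi$ tends to zero.

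Along such a sequence, $\tilde u=K*\tilde\omega$ converges uniformly to $u$ by Lemma \ref{lem:yud}. Lemmas \ref{lem:weak} and \ref{lem:quad}(ii), applied with $\tilde\omega$ as the reference solution, give
\[
\Big|\frac{\mathrm d}{\mathrm dt}\langle w,\Theta\rangle-\cB(u,w;\Theta)\Big|\lesssim\|\Theta\|_{C^2}\Big(\|\tilde u-u\|_\infty+\|v_0\|_{3/2}^{1/3}\Big)\longrightarrow0 .
\]
In particular, $\partial_tw$ is bounded in $L^\infty_tH^{-4}$. By the Arzel\`a--Ascoli theorem, the sequence is precompact in $C([0,T],H^{-4})$. Every limit solves \eqref{eq:lin} with zero datum, and so vanishes by Proposition \ref{prop:lin}.
\end{proof}

\subsection{The second variation of the Euler flow}
For a smooth vector field $\zeta$ and a smooth function $\xi$, define
\[
\cC(\zeta,\xi)(x)=\int\big(\zeta(x)-\zeta(y)\big)\cdot\nabla K(x-y)\,\xi(y)\dd y .
\]

\begin{lemma}\label{lem:comm}
Let $z=K*\xi$ and $4/3\le p\le8$. Then $\cC(\zeta,\xi)=\zeta\cdot\nabla z-K*\dv(\zeta\xi)$, and
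\begin{equation}\label{eq:Ca}
\|\cC(\zeta,\xi)\|_p\le C\big\||\zeta|\,(|\nabla z|+|\xi|)\big\|_p .
\end{equation}
If $\dv\zeta=0$, then also
\begin{equation}\label{eq:Cb}
\|\cC(\zeta,\xi)\|_p\le C\big\||\nabla\zeta|\,|z|\big\|_p,\qquad
\|\nabla\cC(\zeta,\xi)\|_p\le C\big\||\nabla\zeta|\,|\nabla z|\big\|_p .
\end{equation}
\end{lemma}

\begin{proof}
The identity follows by integration by parts in $y$. There is no boundary term at $y=x$, because $\zeta(x)-\zeta(y)$ vanishes there. The Calder\'on--Zygmund inequality then gives \eqref{eq:Ca}.

If $\dv\zeta=0$, the field $\cC=\cC(\zeta,\xi)$ has mean zero, and
\[
\dv\cC=\partial_i\zeta_j\,\partial_jz_i=\partial_j(z_i\,\partial_i\zeta_j),\qquad
\curl\cC=\partial_1\zeta_j\,\partial_jz_2-\partial_2\zeta_j\,\partial_jz_1=\partial_j(z_2\,\partial_1\zeta_j-z_1\,\partial_2\zeta_j).
\]
Since $\cC=\nabla G*\dv\cC+K*\curl\cC$, both bounds in \eqref{eq:Cb} follow from the Calder\'on--Zygmund inequality.
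\end{proof}

For bounded mean-zero functions $m_1,\dots,m_n$, put
\begin{equation}\label{eq:Sigma}
\alpha_k=\|K*m_k\|_8,\qquad\beta_k=\|m_k\|_8,\qquad\Sigma=\sum_{k=1}^n\sqrt{\alpha_k\beta_k}.
\end{equation}
Since $K\in L^1$, we have $\alpha_k\le C\beta_k$, and hence $\sum_k\alpha_k\le C\Sigma$.

\begin{proposition}\label{prop:second}
Assume {\rm(A3)}. Let $m=\sum_km_k$ satisfy $\omega_0+m\in\cY$, and let $\tilde\omega$ be the Yudovich solution with datum $\omega_0+m$. Then for all $t\le T$ and all smooth $\varphi$,
\[
\big|\big\langle\tilde\omega_t-\omega_t-\curl S_t(K*m),\varphi\big\rangle\big|\lesssim\|\varphi\|_{C^2}\,\Sigma^2 ,
\]
with a constant that depends only on $A$ and $T$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to smooth data.} Mollify $\omega_0$ and all $m_k$ at the same scale. The two initial data stay in $\cY$, and $\Sigma$ does not increase. As the scale tends to zero, the Euler velocities converge uniformly by Lemma \ref{lem:yud}. The linearized solutions are bounded by Proposition \ref{prop:lin}. They converge to $S_t(K*m)$ by compactness and uniqueness, as in the proof of Proposition \ref{prop:first}. We may therefore assume that $\omega_0$ and the $m_k$ are smooth.

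\emph{Step 2: the variational equations.} For $a\in[0,1]$, let $X^a$ be the flow with datum $\omega_0+am\in\cY$, and set
\[
\Phi(a)=\int\varphi(X^a_t(y))\,(\omega_0+am)(y)\dd y .
\]
The derivative of the velocity in $a$ at $a=0$ solves \eqref{eq:lin}. Thus $\Phi'(0)=\langle\curl S_t(K*m),\varphi\rangle$, and it suffices to prove
\begin{equation}\label{eq:goal}
|\Phi''(a)|\lesssim\|\varphi\|_{C^2}\Sigma^2,\qquad0\le a\le1 .
\end{equation}

Fix $a$. For the rest of the proof, $X$, $\omega$ and $u$ refer to the datum $\omega_0+am$. Define
\[
\xi=m\circ X^{-1},\qquad\zeta=(\partial_aX^a)\circ X^{-1},\qquad\kappa=(\partial_a^2X^a)\circ X^{-1}.
\]
We differentiate twice in $a$ the equation
\[
\partial_tX^a(y)=\int K\big(X^a(y)-X^a(y')\big)(\omega_0+am)(y')\dd y' .
\]
This is legitimate, because for smooth flows all the integrands are $O(|y-y'|^{-1})$. The result is
\begin{equation}\label{eq:var}
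D_t\zeta=\cC(\zeta,\omega)+K*\xi,\qquad D_t\kappa=\cC(\kappa,\omega)+2\,\cC(\zeta,\xi)+\cD ,
\end{equation}
with zero initial data, where
\[
\cD(x)=\int\nabla^2K(x-y)\big[\zeta(x)-\zeta(y),\zeta(x)-\zeta(y)\big]\,\omega(y)\dd y .
\]
Moreover,
\begin{equation}\label{eq:Phi}
\Phi''(a)=\int\big(\nabla\varphi\cdot\kappa+\nabla^2\varphi[\zeta,\zeta]\big)\,\omega+2\int(\nabla\varphi\cdot\zeta)\,\xi .
\end{equation}

\emph{Step 3: the first variation.} Let $\xi^k=m_k\circ X^{-1}$ and $z^k=K*\xi^k$. Let $\zeta^k$ be the first variation of the flow in the direction $m_k$, composed with $X^{-1}$. By linearity, $\xi=\sum_k\xi^k$ and $\zeta=\sum_k\zeta^k$. Each $\zeta^k$ is divergence free, because all the flows preserve measure. Since $\xi^k$ is transported by $u$, we have
\begin{gather*}
D_tz^k=\cC(u,\xi^k),\qquad D_t\zeta^k=\cC(\zeta^k,\omega)+z^k,\\
D_t\partial_i\zeta^k=-\partial_iu\cdot\nabla\zeta^k+\partial_i\cC(\zeta^k,\omega)+\partial_iz^k .
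\end{gather*}
Also $\|\xi^k\|_8=\beta_k$ and $\|\nabla z^k\|_8\le C\beta_k$. For $4\le p\le8$, Lemma \ref{lem:comm} now gives
\[
\|D_t(z^k,\zeta^k)\|_p\le C\big\|(1+|\nabla u|)(z^k,\zeta^k)\big\|_p,\qquad
\|D_t\nabla\zeta^k\|_p\le C\big\||\nabla u|\,\nabla\zeta^k\big\|_p+C\beta_k .
\]
By Lemma \ref{lem:loss} with $(p_0,p_1)=(8,4)$, uniformly on $[0,T]$,
\begin{equation}\label{eq:first}
\|z^k\|_4+\|\zeta^k\|_4\lesssim\alpha_k,\qquad\|\nabla\zeta^k\|_4\lesssim\beta_k .
\end{equation}

\emph{Step 4: the second variation.} By \eqref{eq:Ca}, \eqref{eq:Cb} and \eqref{eq:first},
\[
\|\cC(\zeta^j,\xi^k)\|_2\lesssim\min(\alpha_j\beta_k,\ \beta_j\alpha_k)\le\sqrt{\alpha_j\beta_j\alpha_k\beta_k}.
\]
Hence $\|\cC(\zeta,\xi)\|_2\lesssim\Sigma^2$. Next, $|\nabla^2K(h)|\le C|h|^{-3}$ and $|\omega|\le2$. Minkowski's inequality, used twice, gives
\begin{align*}
\|\cD\|_2^{1/2}&\le C\sum_k\Big(\int_{|h|\le1}\|\zeta^k(\cdot+h)-\zeta^k\|_4^2\,\frac{\mathrm dh}{|h|^3}\Big)^{1/2}\\
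&\lesssim\sum_k\Big(\int_{\mathbb R^2}\min(\alpha_k,\beta_k|h|)^2\,\frac{\mathrm dh}{|h|^3}\Big)^{1/2}=\sqrt{4\pi}\,\Sigma .
\end{align*}
Apply \eqref{eq:Ca} and Lemma \ref{lem:loss}, with $(p_0,p_1)=(2,4/3)$, to the second equation in \eqref{eq:var}. This yields $\|\kappa\|_{4/3}\lesssim\Sigma^2$.

Since $\|\zeta\|_4\lesssim\sum_k\alpha_k\lesssim\Sigma$, the first integral in \eqref{eq:Phi} satisfies the bound \eqref{eq:goal}. For the second, we either estimate each term directly or integrate by parts using $\xi^k=\curl z^k$. The two bounds give
\[
\Big|\int(\nabla\varphi\cdot\zeta^j)\,\xi^k\Big|\lesssim\|\varphi\|_{C^2}\min(\alpha_j\beta_k,\ \beta_j\alpha_k).
\]
Summing over $j$ and $k$ completes the proof of \eqref{eq:goal}.
\end{proof}

\subsection{Decomposition of the initial fluctuation}
We begin with a deterministic fact.

\begin{lemma}\label{lem:cell}
Partition $\T$ into half-open squares of side $h$, and let the measure $\sigma$ have zero mass on each square. Let $\bar\sigma$ be the function equal to $h^{-2}|\sigma|(Q)$ on each square $Q$. Then
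\[
\|K*\sigma\|_{3/2}\le Ch\|\bar\sigma\|_{3/2}.
\]
If $\sigma$ is a function, then $\|K*\sigma\|_p\le Ch\|\sigma\|_p$ for $3/2\le p\le8$.
\end{lemma}

\begin{proof}
For a smooth vector field $f$ we have $\langle K*\sigma,f\rangle=-\langle\sigma,\phi\rangle$, where $\phi=K_i*f_i$ satisfies $\|\nabla\phi\|_{p'}\le C\|f\|_{p'}$. On each square we may subtract a constant from $\phi$. Poincar\'e's inequality then gives the second bound. For the first, use Morrey's inequality $\operatorname{osc}_Q\phi\le Ch(h^{-2}\int_Q|\nabla\phi|^3)^{1/3}$ and sum by H\"older's inequality.
\end{proof}

For the rest of this section we assume (A1) and (A2), and write $\nu_0=\mu^N_0-\omega_0$. For a random function $f$, let
\[
[f]_p=\big(\E\|f\|_p^p\big)^{1/p}.
\]

\begin{lemma}\label{lem:init}
For $N\ge2$, we have $[K*\nu_0]_{3/2}\le C\sqrt{\log N/N}$.
\end{lemma}

\begin{proof}
For $1\le p\le2$, independent centered variables satisfy $\E|\sum_iZ_i|^p\le C\sum_i\E|Z_i|^p$. Hence $[F*\nu_0]_p\le CN^{1/p-1}\|F\|_p$. Use this with $p=2$ for $F=K\one_{|x|>N^{-1/2}}$, whose norm is $O(\sqrt{\log N})$. Then use it with $p=3/2$ for $F=K\one_{|x|\le N^{-1/2}}$, whose norm is $O(N^{-1/6})$.
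\end{proof}

A Calder\'on--Zygmund stopping time removes the logarithm.

\begin{lemma}\label{lem:dec}
Let $0<\delta\le1\le M$ and $N\ge4M^2$. There are random bounded mean-zero functions $m_1,\dots,m_n$, with sum $m$, such that
\[
\|m\|_\infty\le\delta,\qquad\E\,\Sigma^2\le\frac C{M\sqrt N},\qquad[K*(\nu_0-m)]_{3/2}\le\frac{C(M+\delta^{-1})}{\sqrt N},
\]
where $\Sigma$ is given by \eqref{eq:Sigma}.
\end{lemma}

\begin{proof}
Choose $n$ with $2^n\le\sqrt N/M<2^{n+1}$. For $0\le k\le n$, let $\rho_k$ equal $4^k\nu_0(Q)$ on each dyadic square $Q$ of side $2^{-k}$. Then $\rho_0=0$. The number of vortices in $Q$ is binomial, and $4^k\le N$. Rosenthal's inequality gives
\[
\E|\nu_0(Q)|^8\le C\big((4^{-k}/N)^4+4^{-k}N^{-7}\big)\le C(4^{-k}/N)^4 .
\]
With $d_k=\rho_k-\rho_{k-1}$, it follows that
\begin{equation}\label{eq:mom}
[\rho_k]_8+[d_k]_8\le C\,2^kN^{-1/2}.
\end{equation}

Let $U_k$ be the set of points $x$ such that, for each $1\le j\le k$, we have $|\rho_j|\le\delta$ on the whole dyadic square of side $2^{1-j}$ containing $x$. Define
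\[
m_k=\one_{U_k}d_k .
\]
The sets $U_k$ decrease, so the sum telescopes. At each point, $m$ equals $\rho_k$ for the last $k\le n$ such that the point lies in $U_k$, and equals zero if there is no such $k$. Hence $|m|\le\delta$.

Each $U_k$ is a union of dyadic squares of side $2^{1-k}$, and $d_k$ has mean zero on every such square. By Lemma \ref{lem:cell}, $\alpha_k\le C2^{-k}\beta_k$. Therefore \eqref{eq:mom} gives
\[
(\E\,\Sigma^2)^{1/2}\le C\sum_{k\le n}2^{-k/2}[d_k]_8\le C\,2^{n/2}N^{-1/2},
\]
which is the second assertion.

For the third, write
\[
\nu_0-m=(\nu_0-\rho_n)+\sum_{k\le n}\one_{U_k^c}d_k .
\]
The measure $\sigma=\nu_0-\rho_n$ has zero mass on each dyadic square of side $2^{-n}$. Since $|\nu_0|\le\nu_0+2\dd x$, it satisfies $\bar\sigma\le2|\rho_n|+2$. By Lemma \ref{lem:cell} and \eqref{eq:mom},
\[
[K*\sigma]_{3/2}\le C2^{-n}\le CM/\sqrt N .
\]
By Chebyshev's inequality,
\[
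\E|U_k^c|\le4\delta^{-3}\sum_{j\le k}[\rho_j]_3^3\le C\big(\delta^{-1}2^kN^{-1/2}\big)^3 .
\]
Lemma \ref{lem:cell} and H\"older's inequality now give
\[
\sum_{k\le n}[K*(\one_{U_k^c}d_k)]_{3/2}\le C\sum_{k\le n}2^{-k}[d_k]_3\big(\E|U_k^c|\big)^{1/3}\le\frac{C2^n}{\delta N}\le\frac C{\delta\sqrt N}.\qedhere
\]
\end{proof}

\subsection{Gaussianity}
Write $\bar\eta^N_t=\curl S_t(K*\eta^N_0)$ for the linear evolution of the initial fluctuation.

\begin{lemma}\label{lem:gauss}
Let $\omega$ be admissible. Then $\E\sup_{t\le T}\|\bar\eta^N_t\|_{H^{-5}}\lesssim1$, and $\bar\eta^N$ converges in law in $C([0,T],H^{-5})$ to the centered Gaussian process $\eta$ with covariance \eqref{eq:cov}. Moreover, $\E\|\eta_t\|_{H^{-5}}^2>0$ for every $t\le T$.
\end{lemma}

\begin{proof}
Let $\mathcal H=H^1((0,T),H^{-5})$. This separable Hilbert space embeds continuously in $C([0,T],H^{-5})$. By Proposition \ref{prop:lin} and the equation, the map $w_0\mapsto(\curl S_tw_0)_{t\le T}$ is bounded from $L^{3/2}_{\rm df}$ to $\mathcal H$. Therefore
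\[
Y(x)=\big(\curl S_tK(\cdot-x)\big)_{t\le T}
\]
defines a continuous map from $\T$ to $\mathcal H$, and
\[
\bar\eta^N=\frac\Gamma{\sqrt N}\sum_{i=1}^N\big(Y(x_i(0))-\E Y(x_1(0))\big).
\]
The summands are bounded, independent and identically distributed. This gives the moment bound. The central limit theorem in Hilbert spaces \cite[Chapter 10]{LT} gives the convergence, and \eqref{eq:cov} is the covariance of $\Gamma Y(x_1(0))$.

Finally, $S_t$ is injective, so the values $Y(x)_t$ are distinct for distinct $x$. Since $x_1(0)$ has a density, $Y(x_1(0))_t$ has positive variance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
The first bound in \eqref{eq:rates} follows from Theorem \ref{thm:stab} and Lemma \ref{lem:init}. By Lemma \ref{lem:gauss}, all the other assertions follow from \eqref{eq:linearization}, which we now prove.

Take $\delta$ from \eqref{eq:delta}, fix $M\ge1$, and let $m$ be given by Lemma \ref{lem:dec}. Let $\tilde\omega$ be the Yudovich solution with datum $\omega_0+m\in\cY$, and put $v=K*(\mu^N-\tilde\omega)$. Since $m$ has mean zero, $\mu^N$ and $\tilde\omega$ have the same total mass. We have
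\[
\eta^N_t-\bar\eta^N_t=\sqrt N\,\curl(v_t-S_tv_0)+\sqrt N\,\big(\tilde\omega_t-\omega_t-\curl S_t(K*m)\big).
\]
Propositions \ref{prop:first} and \ref{prop:second} are deterministic, so they apply to each realization. Since $\|K*m\|_2\le C\Sigma$, they give
\[
\E\sup_{t\le T}\|\eta^N_t-\bar\eta^N_t\|_{H^{-5}}\lesssim\E\Big[\sqrt N\,\|v_0\|_{3/2}\ \varpi\big(\|v_0\|_{3/2}+C\Sigma\big)\Big]+\sqrt N\,\E\,\Sigma^2 ,
\]
with a constant independent of $M$ and $N$.

By Lemma \ref{lem:dec}, the last term is at most $C/M$. For fixed $M$, the same lemma shows that the variables $\sqrt N\|v_0\|_{3/2}$ have bounded moments of order $3/2$, so they are uniformly integrable. It also shows that the argument of $\varpi$ tends to zero in probability. As $\varpi$ is bounded, the first term tends to zero. Hence the upper limit of the left-hand side is $O(1/M)$. Letting $M\to\infty$ proves \eqref{eq:linearization}.
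\end{proof}

\section{The Lipschitz Velocity Case}\label{sec:lip}

Under (A4), the perturbed solutions $\tilde\omega$ are not known to be admissible on $[0,T]$. We compare the vortices directly with $\omega$ instead. The fractional regularity of $\omega_0$ gives a power gain that absorbs the logarithm.

\begin{proposition}\label{prop:lip}
Assume {\rm(A1)} and {\rm(A4)}, and let $v=K*(\mu^N-\omega)$. Then
\[
\sup_{t\le T}\|v_t-S_tv_0\|_{H^{-4}}\lesssim\|v_0\|_{3/2}^{1+s/48}.
\]
\end{proposition}

\begin{proof}
Put $\eps=\|v_0\|_{3/2}$ and $w=v-Sv_0$. By Propositions \ref{prop:stab} and \ref{prop:lin}, $\|v_t\|_{4/3}+\|w_t\|_{4/3}\lesssim\eps$. We may thus assume that $\ell:=\eps^{1/12}\le r_0$.

The flow is bi-Lipschitz and preserves measure, so $\omega_t$ is bounded in $H^s$. Interpolation with $L^\infty$ gives $\|\omega_t(\cdot+h)-\omega_t\|_8\lesssim|h|^{s/4}$. The same bound holds for $\nabla u_t$ by the Calder\'on--Zygmund inequality. Since $\chi$ is even, the field $u^\ell=\chi_\ell*u$ satisfies
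\begin{equation}\label{eq:ul}
\|u-u^\ell\|_8\lesssim\ell^{1+s/4},\qquad\|\nabla^{j+1}u^\ell\|_\infty\lesssim\ell^{-j}\quad(0\le j\le3).
\end{equation}

Fix $t\le T$ and a test field $\Theta^*$ with $\|\Theta^*\|_{H^4}\le1$. On $[0,t]$, solve the backward linear equation
\[
\partial_\tau\Theta+\Pi\big(u^\ell\cdot\nabla\Theta-\Theta_i\nabla u^\ell_i\big)=0,\qquad\Theta|_{\tau=t}=\Theta^* .
\]
Its solution is smooth in space and divergence free. It satisfies $\langle w,\partial_\tau\Theta\rangle+\cB(u^\ell,w;\Theta)=0$. The equation can also be written as
\[
\partial_\tau\Theta+u^\ell\cdot\nabla\Theta=(I-\Pi)(\Theta\cdot\nabla u^\ell)+\Pi(\Theta_i\nabla u^\ell_i).
\]
Differentiate this up to three times in space. By \eqref{eq:ul}, the $L^8$ boundedness of $\Pi$ and Gr\"onwall's inequality,
\[
\sup_{\tau\le t}\ \sum_{j=0}^3\ell^j\|\nabla^j\Theta\|_8\lesssim\|\Theta^*\|_{W^{3,8}}\lesssim1 .
\]
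In particular, $\|\nabla\Theta\|_8\lesssim\ell^{-1}$ and $\|\Theta\|_{C^2}\lesssim\ell^{-3}$.

Since $w_0=0$, Lemmas \ref{lem:weak} and \ref{lem:quad}(ii) give
\[
|\langle w_t,\Theta^*\rangle|\le\int_0^t\big(|\cB(u-u^\ell,w;\Theta)|+|\cQ_\tau(\Theta)|\big)\dd\tau\lesssim\eps\,\ell^{s/4}+\eps^{4/3}\ell^{-3}\lesssim\eps^{1+s/48}.
\]
As $w_t$ is divergence free, this bounds its $H^{-4}$ norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
By Proposition \ref{prop:lip} and Lemma \ref{lem:init},
\[
\E\sup_{t\le T}\|\eta^N_t-\bar\eta^N_t\|_{H^{-5}}\lesssim\sqrt N\Big(\frac{\log N}N\Big)^{\frac12+\frac s{96}}\lesssim N^{-s/100}.
\]
The remaining assertions follow from Theorem \ref{thm:stab} and Lemmas \ref{lem:init} and \ref{lem:gauss}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Examples}

\begin{example}[Continuous vorticity]
Let $\omega_0$ be any continuous probability density. Then $J(\omega_0)=0$, and Theorems \ref{thm:stab} and \ref{thm:clt} hold for every $T$. The density may vanish on an open set, and the velocity need not be Lipschitz even at time zero.
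\end{example}

\begin{example}[Vortex patches]
Let $\omega_0=\one_U$, where $U$ is any measurable set of positive area. Then $J(\omega_0)\le1/2$, so Theorems \ref{thm:stab} and \ref{thm:clt} hold for $T<2c_*$.

If $U$ is a $C^{1,\alpha}$ domain, the velocity stays Lipschitz for all times by the theorem of Chemin \cite{Che} and of Bertozzi and Constantin \cite{BeC}. That theorem is stated in the plane. It carries over to the torus, where the kernel differs locally by a smooth term. Since $\one_U\in H^s$ for $s<1/2$, Theorem \ref{thm:lip} then holds for every $T$.
\end{example}

\begin{example}[The Bahouri--Chemin flow]
Let $\omega_0=1+\operatorname{sgn}(\sin2\pi x_1\,\sin2\pi x_2)$, a periodic version of the example in \cite{BC}. Its flow fails to be Lipschitz at every positive time. Nevertheless $J(\omega_0)=1$, so the optimal rates and the central limit theorem hold for $T<c_*$.
\end{example}

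\subsection{Vortices on a grid}
Divide $\T$ into $N$ squares $Q_i$ of side $h=N^{-1/2}$. Place a vortex of circulation $\gamma_i=\int_{Q_i}\omega_0$ at the center of $Q_i$, omitting those with $\gamma_i=0$.

\begin{corollary}\label{cor:grid}
Assume {\rm(A1)}, and either {\rm(A3)} or {\rm(A4)}. For these data and every $t\le T$,
\[
N^{-1/2}\lesssim W_1(\mu^N_t,\omega_t)\le\|K*(\mu^N_t-\omega_t)\|_{4/3}\lesssim N^{-1/2}.
\]
\end{corollary}

\begin{proof}
Lemma \ref{lem:cell} gives $\|K*(\mu^N_0-\omega_0)\|_{3/2}\le Ch$, and Theorem \ref{thm:stab} gives the upper bound.

For the lower bound, let $\varphi$ be the distance to the set of vortices at time $t$, and let $r^2=\Gamma/(2\pi N)$. Since $0\le\omega_t\le1$, the set $\{\varphi\le r\}$ has $\omega_t$-mass at most $\Gamma/2$. Hence $W_1(\mu^N_t,\omega_t)\ge\langle\omega_t,\varphi\rangle\ge r\Gamma/2$.
\end{proof}

\appendix

\section{Classical results}\label{app:tools}

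\begin{lemma}[\cite{Yud,MB,MP,EM}]\label{lem:yud}
Let $\|\sigma\|_\infty\le2$.
\begin{enumerate}[label=\rm(\roman*)]
\item Equation \eqref{eq:euler} has a unique bounded weak solution with datum $\sigma$. Its velocity is continuous, its flow $X_t$ consists of measure-preserving homeomorphisms, and the solution equals $\sigma\circ X_t^{-1}$.
\item For $t\le T$, the maps $X_t^{-1}$ are H\"older continuous, with exponent and constant depending only on $T$.
\item If $\|\sigma_n\|_\infty\le2$ and $K*\sigma_n\to K*\sigma$ in $L^2$, then the velocities converge uniformly on $[0,T]\times\T$.
\item If the datum is smooth and depends smoothly on finitely many parameters, then the solution and its flow are smooth in time, space and the parameters.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{Ste,CDL}]\label{lem:harm}
\begin{enumerate}[label=\rm(\roman*)]
\item The operator $\cM$ is bounded on $L^p$, uniformly for $p\ge6/5$.
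\item For $1<p<\infty$, the operator $f\mapsto\nabla^2G*f$ has norm at most $C\max(p,p')$ on $L^p$. For each $\alpha\in(0,1)$, it is bounded from $C^\alpha$ to $L^\infty$.
\item If $u\in W^{1,1}$ is continuous, then $|u(x)-u(y)|\le C|x-y|\big(\cM\nabla u(x)+\cM\nabla u(y)\big)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{DL}]\label{lem:dl}
Let $u$ be divergence free and belong to $L^\infty_tW^{1,q}$ for all $q<\infty$. Let $1<p<\infty$ and $f\in L^1_tL^p$. If $w\in L^\infty_tL^p$ is weakly continuous in time and solves $\partial_tw+\partial_j(u_jw)=f$ in distributions, then
\[
\|w_t\|_p\le\|w_0\|_p+\int_0^t\|f_\tau\|_p\dd\tau .
\]
\end{lemma}

\section{Proof of Lemma \ref{lem:loss}}\label{app:loss}

We use a weighted norm of the kind familiar from the abstract Cauchy--Kovalevskaya theorem \cite{Nis}.

\begin{proof}
Put $\vartheta=1/p_1-1/p_0$ and $\Lambda=8C_1(1+A)$, and define
\[
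d(p,t)=\frac1p-\frac1{p_0}-\frac{\vartheta t}{2T}.
\]
Let $Y$ be the supremum of $d(p,t)\,e^{-\Lambda t}\|f_t\|_p$ over all $t\le T$ and $p\in[p_1,p_0)$ with $d(p,t)>0$. It is finite by assumption.

Fix such a pair $(p,t)$. In \eqref{eq:loss}, choose
\[
\frac1{\tilde p(\tau)}=\frac1p-\frac{d(p,\tau)}2 .
\]
Then $q(\tau)=2/d(p,\tau)\ge2$ and $d(\tilde p(\tau),\tau)=d(p,\tau)/2$. By \eqref{eq:adm},
\begin{align*}
\|f_t\|_p&\le a+2C_1Y\int_0^te^{\Lambda\tau}\Big(\frac{1+A}{d(p,\tau)}+\frac{2c_0}{T\,d(p,\tau)^2}\Big)\dd\tau\\
&\le a+\frac{Ye^{\Lambda t}}{d(p,t)}\Big(\frac{2C_1(1+A)}\Lambda+\frac{8C_1c_0}\vartheta\Big).
\end{align*}
Each term in the last bracket is at most $1/4$. Thus $Y\le a\vartheta+Y/2$, which gives $Y\le2a\vartheta$. Since $d(p_1,t)\ge\vartheta/2$ on $[0,T]$, the lemma follows.
\end{proof}

\end{document}
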